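\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}

\begin{document}
\title{Uniqueness and conformal invariance of the ground state\\ in the spin-boson model with non-commuting couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a degenerate atom coupled weakly and symmetrically to slightly sub-Ohmic Bose fields, we prove that the ground state is unique and that its atomic correlation functions have a universal, non-Gaussian, M\"obius covariant scaling limit. This establishes the critical phase of the Bose--Kondo model, with its exact exponent. At strong coupling uniqueness fails.
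\end{abstract}

\textbf{Mathematics Subject Classification (2020)}. 81T17, 81T40, 82B27 \\

\textbf{keywords}. renormalization group, ground state, uniqueness, Bose--Kondo model, conformal invariance

\section{Introduction}

The operator theoretic renormalization group of Bach, Fr\"ohlich, and Sigal \cite{BFS,BCFS} constructs ground states by showing that the interaction between an atom and a massless field dies out at low energy. Hasler and Herbst \cite{HH} proved that such a ground state is unique when the norms of the effective interactions are square summable. Their theorem covers the infrared critical spin-boson model, where the atomic ground state is simple and a symmetry removes the terms linear in the field \cite{HHsb,BBKM}. That model is equivalent to an Ising chain and can also be studied by correlation inequalities \cite{Sp,HHS}. Degenerate atoms were treated by Hasler and Lange \cite{HL} under an infrared condition which again makes the interaction die out.

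If the atom is degenerate, the coupling matrices do not commute, and there is no infrared regularization, then none of these methods applies. The basic example is a spin coupled isotropically to three fields of spectral density $\omega^{1-\eps}$, known as the Bose--Kondo or $SU(2)$ spin-boson model. Perturbation theory predicts that for small $\eps>0$ the flow ends at an interacting fixed point, where the spin correlation decays exactly like $t^{-\eps}$ \cite{SS,Se,SBV,ZS}. Simulations support this \cite{GWDV,WV}. The fixed point is studied in physics as a conformal line defect \cite{CKMR,BBSG}. We know of no previous proof of its existence, of the exponent, or of conformal invariance. For long range Euclidean field theories, non-Gaussian fixed points were constructed in \cite{BMS,GMR} and scale invariant two-point functions in \cite{GMRS}. Conformal invariance is derived in that setting to all orders of perturbation theory in \cite{PRRZ}, and is posed as a problem in \cite[Section 8.1.3]{GMR}.

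In the present paper we prove these predictions for small $\eps$ and small coupling, for correlation functions of every order. The effective couplings are not square summable. It is this divergence which erases the degeneracy of the atom and makes the ground state unique. We add the bosons one energy shell at a time, following Wilson \cite{W} and Pizzo \cite{P}. The main estimate says that symmetric perturbations have scaling dimension strictly larger than one. Its proof uses an infinitesimal Schrieffer--Wolff transformation \cite{SW} at each scale. We then show that the terms which break the Ward identities vanish in the scaling limit, a strategy familiar from physics \cite{Pol,PRRZ}.

Section~\ref{sec:abst} contains the main result, Theorem~\ref{thm:main}, and its proof. In Section~\ref{sec:app} we specialize it to the Bose--Kondo model and two of its relatives. The Appendix shows that the symmetry is spontaneously broken at strong coupling, so that there is a phase transition. We do not study the transition point itself.

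\section{An Abstract Result}\label{sec:abst}

Let $K$ be a compact group. Suppose $U$ is an irreducible unitary representation of $K$ on a space $V$ with $2\le\dim V<\infty$, and $\mathcal R$ is an orthogonal representation on $\R^d$. A $d$-tuple of operators is a \emph{vector operator} if $UX_aU^*=\sum_b\mathcal R_{ba}X_b$ throughout $K$. We assume that $S=(S_1,\dots,S_d)$ is a Hermitian vector operator on $V$ such that
\begin{itemize}
\item[(a)] only multiples of the identity commute with all the $S_a$,
\item[(b)] every vector operator on $V$ is a complex multiple of $S$.
\end{itemize}
By Schur's lemma $S^2=\sum_aS_a^2$ is a scalar. By (a), the map $\Lambda(X)=\sum_a[S_a,[S_a,X]]$ is positive definite on traceless matrices for the Hilbert--Schmidt inner product. By (b), $\Lambda(S)$ is a positive multiple of $S$. We normalize $S$ so that
\begin{equation}\label{casimir}
\Lambda(S_b)=2S_b,\qquad\text{that is,}\qquad \sum_aS_aS_bS_a=(S^2-1)S_b .
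\end{equation}
The trace on $V$ is normalized by $\tr 1=1$.

Let $\FF$ be the Fock space over $L^2(\R_+;\C^d)$, with vacuum $\Omega$ and field energy $H_f=d\Gamma(\omega)$. For real $f$ put $\phi_a(f)=a_a^*(f)+a_a(f)$. On $V\otimes\FF$ define
\begin{equation}\label{ham}
H=H_f+g\,S\cdot\phi(v),\qquad v(\omega)=\omega^{(1-\eps)/2}\kappa(\omega),\qquad 0\le\eps<1 .
\end{equation}
The cutoff $\kappa:\R_+\to[0,1]$ is measurable, vanishes on $(1,\infty)$, and equals $1$ on some interval $(0,\omega_0]$. Then $H$ is self-adjoint on $D(H_f)$, bounded below, and invariant under the natural action of $K$. Note that $v/\omega\notin L^2$.

It will turn out that $H$ has no ground state vector, so we define ground states as limits. Let $H^{(j)}$ be the operator \eqref{ham} with $v$ replaced by $\chi_jv$, minus the infimum of its spectrum. Here $0\le\chi_j\le1$ and $\chi_j=1$ on $[\omega_j,\infty)$, where $\omega_j\to0$. The choice $\chi_j\equiv1$ is allowed. A \emph{minimizing sequence} consists of such operators together with unit vectors $\psi_j$ satisfying $\la\psi_j,H^{(j)}\psi_j\ra\to0$. An \emph{observable} is a bounded operator which, for some $\sigma>0$, acts only on $V$ and on the bosons with $\omega>\sigma$. For an observable $B$ and times $t_1<\dots<t_r$ consider
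\begin{align}
\la B\ra_\infty&=\lim_j\la\psi_j,B\psi_j\ra,\label{state}\\
G_{\mathbf a}(\mathbf t)&=\lim_j\la\psi_j,S_{a_1}e^{-(t_2-t_1)H^{(j)}}S_{a_2}\cdots e^{-(t_r-t_{r-1})H^{(j)}}S_{a_r}\psi_j\ra .\label{corr}
\end{align}
We extend $G$ to all distinct times by symmetry in the pairs $(a_i,t_i)$.

\begin{theorem}\label{thm:main}
Under the hypotheses above there exist $\eps_0>0$ and, for every $\omega_0$, a number $g_0(\omega_0)>0$ such that the following hold for $0\le\eps\le\eps_0$ and $0<g\le g_0(\omega_0)$.
\begin{itemize}
\item[(i)] The limits \eqref{state} and \eqref{corr} exist and are the same for all minimizing sequences. In particular they are $K$-invariant. The operator $H$ has no ground state in $V\otimes\FF$.
\item[(ii)] If $\eps=0$, then $(2g^2\log L)^{r/2}G_{\mathbf a}(L\mathbf t)\to\tr(S_{a_1}\cdots S_{a_r})$ as $L\to\infty$, for $t_1<\dots<t_r$.
\item[(iii)] If $\eps>0$, there are continuous functions $G^*_{\mathbf a}$, independent of $g$ and $\kappa$, such that
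\[
\Big(\frac{2g^2L^{\eps}}{\eps}\Big)^{r/2}G_{\mathbf a}(L\mathbf t)=G^*_{\mathbf a}(\mathbf t)+O(L^{-\eps/2})\qquad(L\to\infty),
\]
locally uniformly in distinct times.
\item[(iv)] For every M\"obius map $\mu\in PSL(2,\R)$ that is finite at $t_1,\dots,t_r$,
\[
G^*_{\mathbf a}(\mu(t_1),\dots,\mu(t_r))\prod_{i=1}^r\mu'(t_i)^{\eps/2}=G^*_{\mathbf a}(t_1,\dots,t_r).
\]
\item[(v)] For fixed $t_1<\dots<t_r$ we have $G^*_{\mathbf a}(\mathbf t)=\tr(S_{a_1}\cdots S_{a_r})+O(\eps^{1/4})$. The two-point function is non-zero and the four-point function violates Wick's rule.
\end{itemize}
\end{theorem}

Thus for $\eps>0$ the scaling limit is neither a decoupled atom, whose correlations do not decay, nor a generalized free field. The proof occupies the rest of this section.

\subsection{The renormalization step}

Define $\rho$ and $\eta$ by $(3\rho)^{1/8}=1/100$ and $\rho^\eta=1/2$, so that $\eta<1/8$. Put $\sigma_n=\rho^n$ and $\delta=\eps/2$, and assume $\eps\le\eta/4$. Constants in this subsection depend only on $S$.

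Let $\HH_n$ be the tensor product of $V$ with the Fock space of the frequencies $\omega>\sigma_n$. Let $H_n$ be the operator \eqref{ham} for these frequencies, minus the infimum of its spectrum, and put $h_n=H_n/\sigma_n$. We prove the following statement by induction.

\medskip\noindent
$(I_n)$ \emph{The spectrum of $h_n$ lies in $\{0\}\cup[1/2,\infty)$. There is a $K$-equivariant isometry $J_n$ of $V$ onto $\ker h_n$, and $J_n^*SJ_n=m_nS$ with $m_n>0$. With}
\[
P_n=J_nJ_n^*,\qquad s_n=S/m_n,\qquad\gamma_n=g\,\sigma_n^{-\delta}m_n,
\]
\emph{we have $\gamma_n\le\bar\gamma$ and}
\begin{equation}\label{ind}
\|(1+h_n)^{-1/8}s_n(1+h_n)^{-1/8}\|\le M,\qquad \|(1+h_n)^{-1/8}P_n^\perp s_nJ_n\|\le M'\gamma_n .
\end{equation}

The norm of a tuple is the maximum over its components. We take $M=16\|S\|$ and then choose $M'$, $\bar\gamma$, $\eps_0$ in this order. The number $\gamma_n$ is the effective coupling. Clearly $(I_0)$ holds, with $m_0=1$, if $g\le\bar\gamma$.

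An \emph{extension} of $H_n$ is an operator $H'$ defined in the same way from the frequencies $\omega>\sigma'$, where $0\le\sigma'\le\sigma_n$, with a coupling function $\chi v$ such that $0\le\chi\le1$ and $\chi=1$ on $(\sigma_n,\infty)$. Measuring the new frequencies in units of $\sigma_n$ gives
\begin{equation}\label{ext}
H'/\sigma_n=h_n+T+W-E,\qquad W=\gamma_n\,s_n\cdot\phi(f).
\end{equation}
Here $T$ is the energy of the new bosons, $E$ is a number, and $0\le f(\omega)\le\omega^{(1-\eps)/2}1_{(0,1]}(\omega)$. For $1/8\le p\le3/4$ we use the norms
\[
\|X\|_{n,p}=\|(1+h_n+T)^{-p}X(1+h_n+T)^{-p}\| .
\]
We identify an operator $X$ on $\HH_n$ with $X\otimes1$. For such an operator $T$ may be omitted from the norm. All unbounded operators to which we apply these norms are defined, together with their adjoints, on the domain of the field energy.

\begin{lemma}\label{lem:weights}
Assume $(I_n)$. Let $\lambda\in\{\rho,1\}$, $A_0=h_n+T+\lambda$, and $A_1=H'/\sigma_n+\lambda$. For $X$ on $\HH_n$,
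\begin{equation}\label{field}
\|A_0^{-p}X\phi_a(f)A_0^{-p'}\|\le C\|X\|_{n,p_0}\qquad\text{if }p,p'\ge p_0,\quad p+p'\ge2p_0+\tfrac12 .
\end{equation}
Moreover $|E|\le C\gamma_n$, $\ \pm(A_1-A_0)\le C\gamma_nA_0$, and $\|A_0^pA_1^{-p}\|\le2$ for $0\le p\le3/4$.
\end{lemma}

\begin{proof}
The norms of $f$ and $f/\sqrt\omega$ are bounded. By the standard field estimate and interpolation, so is that of $(1+T)^{-\alpha}\phi_a(f)(1+T)^{\alpha-1/2}$ for $0\le\alpha\le1/2$. Since $h_n$ and $T$ commute, \eqref{field} follows. With \eqref{ind} it gives $\pm W\le C\gamma_nA_0$, hence the bounds on $E$ and $A_1-A_0$. It also gives $\|A_0^{-1/4}(A_1-A_0)A_0^{-3/4}\|\le C\gamma_n$. Therefore
\[
\|A_0^{3/4}\psi\|\le(1+C\gamma_n)\|A_0^{-1/4}A_1\psi\|\le2\|A_1^{3/4}\psi\|,
\]
where the last step uses operator monotonicity of the square root. Interpolation gives the other values of $p$.
\end{proof}

In particular
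\begin{equation}\label{heat}
\|(1+h_n+T)^pe^{-tH'}\|\le C\big(1+(\sigma_nt)^{-p}\big),
\end{equation}
and $\|X\|_{n+1,p}\le4\|X\|_{n,p}$ for $X$ on $\HH_{n+1}$.

Now take $H'=H_{n+1}$ and $\lambda=\rho$. Write $\gamma=\gamma_n$ and
\[
\ell_n=\int_\rho^1\frac{f(\omega)^2}{\omega^2}\,d\omega,\qquad F=-\gamma\sum_aJ_nS_a\otimes a_a^*(f/\omega)\Omega .
\]

\begin{lemma}\label{lem:step}
Assume $(I_n)$. Then $(I_{n+1})$ holds, except possibly for the bound $\gamma_{n+1}\le\bar\gamma$. We have $1/2\le\gamma_{n+1}/\gamma_n\le5/4$ and
\begin{equation}\label{Jexp}
J_{n+1}=\zeta J_n\otimes\Omega+F+R,\qquad\zeta^2=1-\gamma^2\ell_nS^2+O(\gamma^3),\qquad\|A_0^{3/4}R\|\le C\gamma^2 .
\end{equation}
The component $R_0$ of $R$ without new bosons satisfies $\|A_0^{3/4}R_0\|\le C\gamma^3$. For $X$ on $\HH_n$ and $\hat X=J_n^*XJ_n$,
\begin{align}
J_{n+1}^*XJ_{n+1}&=\hat X-\tfrac12\gamma^2\ell_n\Lambda(\hat X)+O(\gamma^3\|X\|_{n,3/4}),\label{low}\\
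\|X\|_{n+1,p}&\le4\|\hat X\|+\tfrac18\|X\|_{n,p},\label{contr}\\
\|X\|_{n+1,3/4}&\le\tfrac\rho8\|X\|_{n,3/4}\qquad\text{if }X=P_n^\perp XP_n^\perp.\label{contr2}
\end{align}
\end{lemma}

\begin{proof}
The operator $h_n+T$ has kernel $\Ran(J_n\otimes\Omega)$ and gap $\rho$. By Lemma~\ref{lem:weights} and the min-max principle, $\rho h_{n+1}$ has $\dim V$ eigenvalues of size $O(\gamma)$, and the rest of its spectrum lies above $\rho/2$. The span of these eigenvectors projects injectively and equivariantly onto $\Ran(J_n\otimes\Omega)$. It is therefore irreducible, and the eigenvalues all equal $0$. We choose $J_{n+1}$ so that the scalar $\zeta=(J_n\otimes\Omega)^*J_{n+1}$ is positive.

Let $Q$ project onto the orthogonal complement of $\Ran(J_n\otimes\Omega)$. The eigenvalue equation gives
\begin{equation}\label{eigen}
QJ_{n+1}=-(h_n+T-E)^{-1}QWJ_{n+1}.
\end{equation}
Since $\|A_0^{3/4}J_{n+1}\|\le2$, we obtain
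\begin{equation}\label{first}
\|A_0^{3/4}(J_{n+1}-J_n\otimes\Omega)\|\le C\gamma,
\end{equation}
with $C$ independent of $M'$. Together with the second bound in \eqref{ind}, this yields
\begin{equation}\label{WJ}
\|A_0^{-1/4}(WJ_{n+1}+TF)\|\le C\gamma^2 .
\end{equation}
Substitution in \eqref{eigen} proves the bound on $R$. The component of $QWJ_{n+1}$ without new bosons comes from $WR$, which is $O(\gamma^3)$, and from $WF$. The latter contributes $\gamma^2\sum_aP_n^\perp s_{n,a}J_nS_a$ times a bounded number, which is $O(\gamma^3)$ by \eqref{ind}. This proves the bound on $R_0$.

An operator $X$ on $\HH_n$ preserves the number of new bosons. Hence
\[
J_{n+1}^*XJ_{n+1}=\zeta^2\hat X+\gamma^2\ell_n\sum_aS_a\hat XS_a+O(\gamma^3\|X\|_{n,3/4}).
\]
The case $X=1$ determines $\zeta^2$, and \eqref{low} follows.

Lemma~\ref{lem:weights} gives $\|X\|_{n+1,p}\le4\rho^{2p}\|(\rho+h_n)^{-p}X(\rho+h_n)^{-p}\|$. On $\Ran P_n^\perp$ we have $\rho(\rho+h_n)^{-1}\le3\rho(1+h_n)^{-1}$. Our choice of $\rho$ now gives \eqref{contr} and \eqref{contr2}.

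By (b), \eqref{casimir} and \eqref{low},
\begin{equation}\label{mflow}
m_{n+1}=m_n\big(1-\gamma^2\ell_n+O(\gamma^3)\big).
\end{equation}
Thus $m_{n+1}\ge m_n/2$, and $\gamma_{n+1}/\gamma_n$ is bounded as stated. By \eqref{contr}, $\|s_{n+1}\|_{n+1,1/8}\le8\|S\|+M/4\le M$. Finally
\[
s_nJ_{n+1}-J_{n+1}S=P_n^\perp s_nJ_n\otimes\Omega+s_n(J_{n+1}-J_n\otimes\Omega)-(J_{n+1}-J_n\otimes\Omega)S .
\]
Apply $(1+h_{n+1})^{-1/8}P_{n+1}^\perp$ and use \eqref{first}. The result has norm at most $(M'/50+C_1)\gamma$, with $C_1$ independent of $M'$. So the second bound in \eqref{ind} is reproduced with $M'=5C_1$.
\end{proof}

It remains to control the coupling. Choose $g_0(\omega_0)$ so that $\gamma_n\le\bar\gamma$ up to the first $n$ with $\sigma_n\le\omega_0$. From then on $\ell_n=\ell:=\int_\rho^1\omega^{-1-\eps}d\omega$, and \eqref{mflow} reads
\[
\gamma_{n+1}^{-2}=\rho^\eps\gamma_n^{-2}+2\rho^\eps\ell\,(1+r_n),\qquad|r_n|\le C\gamma_n\le\tfrac12 .
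\]
For $\eps=0$ the coupling decreases to zero. For $\eps>0$ we have $\rho^\eps\ell=(1-\rho^\eps)/\eps$, so the right side is a convex combination of $\gamma_n^{-2}$ and $2(1+r_n)/\eps\ge1/\eps$. If $\eps_0\le\bar\gamma^2$, the induction therefore closes. Also $r_n=O(\sqrt\eps)$ eventually. Iterating the recursion, we conclude that
\begin{equation}\label{gflow}
\gamma_n^{-2}\sim2\log(1/\sigma_n)\quad(\eps=0),\qquad\qquad\gamma_n^2=\delta\big(1+O(\sqrt\delta)\big)\quad(\eps>0,\ n\ge n_0).
\end{equation}
For given $\eps$ and $\omega_0$, one $n_0$ works for all $\kappa$ and all $g$ in a compact subset of $(0,g_0]$. We take it so large that $\sigma_{n_0}\le\omega_0$. In both cases $\sum_n\gamma_n^2=\infty$.

\subsection{The flow of operators and uniqueness}

\begin{lemma}\label{lem:flow}
Let $X$ act on $\HH_k$ with $\|X\|_{k,p}\le1$. There are numbers $c_n$ such that $\|X-c_n\|_{n,p}\to0$. If $X$ is invariant, or a vector operator, there is a number $c$, respectively $z$, of modulus at most $C$ such that for all $n\ge k$
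\begin{equation}\label{crude}
\|X-c\|_{n,p}\le C(\sigma_n/\sigma_k)^\eta,\qquad\text{respectively}\qquad\|X-zs_k\|_{n,p}\le C(\sigma_n/\sigma_k)^\eta .
\end{equation}
\end{lemma}

\begin{proof}
Put $c_n=\tr J_n^*XJ_n$ and $y_n=\|X-c_n\|_{n,p}$. Let $x_n$ be the Hilbert--Schmidt norm of $J_n^*XJ_n-c_n$. By \eqref{low}, $|c_{n+1}-c_n|\le C\gamma_n^3y_n$. For large $n$, \eqref{low} and \eqref{contr} give
\begin{equation}\label{rec}
x_{n+1}\le(1-c_*\gamma_n^2)x_n+C\gamma_n^3y_n,\qquad y_{n+1}\le Cx_n+\tfrac14y_n
\end{equation}
with $c_*>0$. Hence $x_n+\gamma_n^{5/2}y_n$ contracts by the factor $1-c_*\gamma_n^2/2$ at each step. Since $\sum\gamma_n^2=\infty$, we get $x_n\to0$ and then $y_n\to0$.

If $X$ is invariant then $x_n=0$, so $y_{n+1}\le y_n/4$ for all $n\ge k$, and we take $c=\lim c_n$. If $X$ is a vector operator, use (b) to define $z_n$ by $J_n^*(X-z_ns_k)J_n=0$, and put $y_n=\|X-z_ns_k\|_{n,p}$. The same estimates give $|z_{n+1}-z_n|m_{n+1}/m_k\le C\gamma_n^3y_n$ and $y_{n+1}\le y_n/4$. As $m_{n+1}\ge m_n/2$, the limit $z$ exists and $|z-z_n|m_n/m_k\le Cy_n$. Since $\|s_k\|_{n,p}\le Mm_n/m_k$, this proves \eqref{crude}.
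\end{proof}

We need a similar result for operators that depend on all frequencies. A \emph{product at scale $k$} is an expression
\[
X(H')=e^{-t_1H'}s_{k,a_1}e^{-(t_2-t_1)H'}\cdots s_{k,a_r}e^{-(\tau-t_r)H'},\qquad0=t_0<t_1<\dots<t_{r+1}=\tau,
\]
where $H'$ extends $H_k$. Constants may now depend on $r$ and on an upper bound for $\sigma_k\tau$. By \eqref{ind} and \eqref{heat},
\begin{equation}\label{prod}
\|X(H')\|\le Cw,\qquad w=\prod_{i=0}^r\big(\sigma_k(t_{i+1}-t_i)\big)^{-1/4}.
\end{equation}
This remains true if different extensions appear in different factors. Adding one more time and integrating it over $(0,\tau)$ multiplies $w$ by at most $C/\sigma_k$. Let $X^\bullet_a$ denote $\sigma_k$ times the integral of the product with $s_{k,a}$ inserted at this additional time.

\begin{lemma}\label{lem:duhamel}
Let $n\ge k$ and $q=\sigma_n/\sigma_k$, and let $H'$ be an extension \eqref{ext} of $H_n$. Then $\|X(H')-X(H_n)\|_{n,1/4}\le Cwq^{1/4}$, and
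\begin{equation}\label{taylor}
X(H')-X(H_n)=-\tau\sigma_n(T-E)X(H_n)-\gamma_kq^{1-\delta}X^\bullet(H_n)\cdot\phi(f)+\tilde R
\end{equation}
with $\|\tilde R\|_{n,3/4}\le Cwq^{5/4}$.
\end{lemma}

\begin{proof}
We have $H'-H_n=\sigma_k\big(q(T-E)+\gamma_kq^{1-\delta}s_k\cdot\phi(f)\big)$. Write $|Y|_{\alpha,\alpha'}=\|(1+T)^{-\alpha}Y(1+T)^{-\alpha'}\|$. By the three lines theorem this is log-convex in $(\alpha,\alpha')$.

Duhamel's formula expresses $\Delta=X(H')-X(H_n)$ as an integral with one insertion of $H_n-H'$. The evolution is by $H'$ on one side of the insertion and by $H_n$ on the other, and we may choose the side. Factors containing only $H_n$ and $s_k$ commute with $T$ and $\phi(f)$. Hence \eqref{prod} gives
\[
|\Delta|_{0,0}\le Cw,\qquad|\Delta|_{1,0}+|\Delta|_{0,1}\le Cwq^{1-\delta}.
\]
It follows that $|\Delta|_{1/2,1/2}\le Cwq^{1-\delta}$ and $|\Delta|_{1/4,1/4}\le Cwq^{(1-\delta)/2}$.

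A second application of Duhamel's formula gives \eqref{taylor}. The remainder $\tilde R$ has two insertions, with $H'$ between them and $H_n$ outside, so $|\tilde R|_{1,1}\le Cwq^{2(1-\delta)}$. From \eqref{taylor} itself, $|\tilde R|_{1/2,1/2}\le Cwq^{1-\delta}$. Thus $|\tilde R|_{3/4,3/4}\le Cwq^{3(1-\delta)/2}$.
\end{proof}

Suppose $X$ is a linear combination, or an integral, of products at scale $k$ whose total weight $w$ is bounded. Suppose its coefficients make it invariant, or a vector operator. Apply Lemma~\ref{lem:flow} to $X(H_k)$ and to each difference $X(H_{j+1})-X(H_j)$, which has norm $O((\sigma_j/\sigma_k)^{1/4})$ by Lemma~\ref{lem:duhamel}. The resulting series are geometric, because $\eta<1/4$ and $m_j/m_{j+1}\le2=\rho^{-\eta}$. We obtain bounded numbers $c$ or $z$, independent of $n$, such that for every extension $H'$ of $H_n$, including $H_n$ itself,
\begin{equation}\label{ope}
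\|X(H')-c\|_{n,1/4}\le Cq^\eta,\qquad\text{respectively}\qquad\|X(H')-zs_k\|_{n,1/4}\le Cq^\eta .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main} (i) and (ii)]
Fix $n$. For large $j$ the operator $H^{(j)}$ extends $H_n$, so $\la\psi_j,(1+h_n+T)\psi_j\ra\le4+o(1)$. For an observable $B$ this gives
\[
\limsup_j|\la\psi_j,B\psi_j\ra-c_n|\le4\|B-c_n\|_{n,1/2}.
\]
The right side tends to zero by Lemma~\ref{lem:flow}. Hence \eqref{state} exists and equals $\lim c_n$. In \eqref{corr} we may add a factor $e^{-H^{(j)}}$ at each end, which produces a product $X$ at scale $0$. By Lemma~\ref{lem:duhamel} the limit exists and equals $\la X(H_n)\ra_\infty+O(\sigma_n^{1/4})$. So it is independent of the sequence and continuous in distinct times. The limits are invariant because $K$ maps minimizing sequences to minimizing sequences.

Next let $\varphi\in\HH_k$, tensored with the vacuum of all lower frequencies. By \eqref{Jexp}, the bound on $R_0$, and the proof of \eqref{contr}, the numbers $x_n=\|J_n^*\varphi\|$ and $y_n=\|(1+h_n)^{-1/2}\varphi\|$ satisfy \eqref{rec}. Thus $y_n\to0$. A normalized ground state $\psi$ of $H$ would satisfy $\|(1+h_n)^{1/2}\psi\|\le2$, so $|\la\psi,\varphi\ra|\le2y_n\to0$. This is impossible, since such vectors $\varphi$ are dense. This proves (i).

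Now choose $k$ with $1\le\sigma_kL<1/\rho$. We claim that
\begin{equation}\label{lead}
G_{\mathbf a}(L\mathbf t)=m_k^r\big(\tr(S_{a_1}\cdots S_{a_r})+O(\gamma_k^{1/2})\big),
\end{equation}
with a constant depending only on $S$ and $t_1<\dots<t_r$. Let $H'$ extend $H_k$. Call $\psi$ soft if $\|\psi\|\le C$ and $\la\psi,(h_k+T)\psi\ra\le C\gamma_k$. By Lemma~\ref{lem:weights} we may replace $h_k+T$ here by $H'/\sigma_k$. The operator $\hat S_a=J_kS_aJ_k^*$ commutes with $h_k+T$, so it preserves softness. For soft $\psi$, \eqref{ind} and the gap give $\|(1+h_k)^{-1/8}(s_{k,a}-\hat S_a)\psi\|\le C\gamma_k^{1/2}$. Hence, for fixed $t>0$,
\[
\big\|(1+H'/\sigma_k)^{1/2}\big(e^{-LtH'}s_{k,a}\psi-\hat S_a\psi\big)\big\|\le C\gamma_k^{1/2}.
\]
In particular $e^{-LtH'}s_{k,a}\psi$ is soft. Iterating this, starting from $\psi_j$, we find
\[
m_k^{-r}G_{\mathbf a}(L\mathbf t)=\la\hat S_{a_1}\cdots\hat S_{a_r}\ra_\infty+O(\gamma_k^{1/2}).
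\]
By invariance the expectation equals $\tr(S_{a_1}\cdots S_{a_r})\la P_k\ra_\infty$, and $\la P_k\ra_\infty=1-O(\gamma_k)$. This proves \eqref{lead}. Part (ii) follows from \eqref{lead} and \eqref{gflow}.
\end{proof}

\subsection{Invariant operators are irrelevant}

From now on $\eps>0$. Fix a smooth function $\chi$ with values in $[0,1]$ which vanishes on $(0,\rho]$ and equals $1$ on $[1,\infty)$. For large $N$ put $\chi_N(\omega)=\chi(\omega/\sigma_{N-1})$, and redefine $H_N$ using the coupling function $v_N=\chi_Nv$. This changes only $f$ and $\ell_{N-1}$ in the last step. The preceding lemmas and \eqref{ope} therefore hold for scales $n\le N$, uniformly in $N$. We write $J=J_N$ and $P=P_N$.

\begin{lemma}\label{lem:irr}
Let $n_0\le k\le N$ and
\[
\Theta=\sigma_kB+u\,gS\cdot\phi(1_{(0,\sigma_k]}v_N),
\]
where $B$ is an invariant operator on $\HH_k$, $u\in\C$, and $\|B\|_{k,3/4}+|u|\le1$. For $k\le n\le N$ there is a bounded invariant operator $Y_n$ on $\HH_n$ such that
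\begin{gather}
\Theta=\mathrm{const}+[H_N,Y_n]+\sigma_n\Theta_n,\label{decomp}\\
\|Y_n\|_{n,1/2}+\|\Theta_n\|_{n,3/4}+\|us_n-[s_n,Y_n]\|_{n,1/2}\le C(\sigma_n/\sigma_k)^\delta .\label{decbound}
\end{gather}
Moreover, for all $t>0$,
\begin{equation}\label{dim}
\|e^{-tH_N}P^\perp\Theta J\|\le Ct^{-1}(\sigma_kt)^{-\delta}.
\end{equation}
\end{lemma}

\begin{proof}
Regard $H_N$ as an extension \eqref{ext} of $H_n$. We construct $\Theta_n$ in the form $B_n+\gamma_nD_n\cdot\phi(f)$, where $B_n=P_n^\perp B_nP_n^\perp$ is invariant, $D_n$ is a vector operator, and both act on $\HH_n$.

\emph{The recursion.} Suppose this has been done at scale $n$, and let primes refer to scale $n+1$. Moving the shell $(\sigma_{n+1},\sigma_n]$ into the first term and changing units replaces $(B_n,D_n)$ by
\[
\tilde B=\rho^{-1}\big(B_n+\gamma_nD_n\cdot\phi(1_{(\rho,1]}f)\big),\qquad\tilde D=(m_n/m')D_n .
\]
By invariance $b=J'^*\tilde BJ'$ is a scalar. Define
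\[
Z'=h'^{-1}P'^\perp\tilde BP'-P'\tilde BP'^\perp h'^{-1},\qquad B'=P'^\perp(\tilde B-b)P'^\perp,\qquad D'=\tilde D-[s',Z'] .
\]
Then $\tilde B=b+[h',Z']+B'$ and $[H_N,Z']=\sigma_{n+1}\big([h',Z']+\gamma'[s',Z']\cdot\phi(f')\big)$. We start at scale $k$ by applying the same definitions to $\tilde B=B$ and $\tilde D=us_k$. This gives \eqref{decomp} with $Y_n=\sum_{j=k}^nZ_j$, to which any constant may be added. It also gives $D_n=us_n-[s_n,Y_n]$.

\emph{The contraction.} By (b) we can write $D_n=u_ns_n+D_n^\circ$ with $J_n^*D_n^\circ J_n=0$. Put $\beta_n=\|B_n\|_{n,3/4}+\|D_n^\circ\|_{n,1/2}$ and $\gamma=\gamma_n$. Since $B_nJ'=B_nR$ by \eqref{Jexp}, and likewise for $B_n^*$, estimate \eqref{field} gives
\begin{equation}\label{Zbound}
|b|+\|(1+h')^{1/4}Z'(1+h')^{1/4}\|+\|[s',Z']\|_{n+1,1/2}\le C\gamma(|u_n|+\beta_n).
\end{equation}
By \eqref{low}, $J'^*\tilde DJ'=u_nS+O(\gamma^3\beta_n)$. Furthermore
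\begin{equation}\label{comm}
J'^*[s'_a,Z']J'=J'^*s'_aP'^\perp h'^{-1}\tilde BJ'+J'^*\tilde Bh'^{-1}P'^\perp s'_aJ' .
\end{equation}
The factor $P'^\perp s'_aJ'$ is $O(\gamma)$ by \eqref{ind}. Hence $B_n$ and $D_n^\circ$ contribute $O(\gamma^2\beta_n)$ to \eqref{comm}. The remaining part of $\tilde B$ is $u_n\rho^{-1}W$, with $W$ the interaction of the shell. By \eqref{WJ}, $\|A_0^{-1/4}(\rho h'F+WJ')\|\le C\gamma^2$. Thus
\[
\big\|(1+h')^{3/4}P'^\perp\big((\rho h')^{-1}WJ'+F\big)\big\|\le C\gamma^2 .
\]
Up to $O(\gamma^3)$, the coefficient of $u_n$ in the second term of \eqref{comm} is therefore
\[
-F^*(s'_aJ'-J'S_a)=-F^*s_{n,a}F+F^*FS_a+O(\gamma^3)=\gamma^2\ell_nS_a+O(\gamma^3),
\]
where we used \eqref{Jexp} and \eqref{casimir}. The coefficient in the first term is the adjoint of this. Together with \eqref{contr}, \eqref{contr2} and \eqref{Zbound}, we obtain
\[
u_{n+1}=(1-2\gamma^2\ell_n)u_n+O(\gamma^3|u_n|+\gamma^2\beta_n),\qquad\beta_{n+1}\le\tfrac14\beta_n+C\gamma(|u_n|+\beta_n).
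\]
These constants depend only on $S$. For $n<N-1$ we have $\ell_n\ge\log(1/\rho)$ and $\gamma^2=\delta(1+O(\sqrt\delta))$. For small $\eps_0$ it follows that
\begin{align*}
|u_{n+1}|+\delta^{3/4}\beta_{n+1}&\le\big(1-2\delta\log(1/\rho)+C\delta^{5/4}\big)|u_n|+\big(\tfrac14+C\delta^{1/4}\big)\delta^{3/4}\beta_n\\
&\le\rho^\delta\big(|u_n|+\delta^{3/4}\beta_n\big).
\end{align*}
The initial step and the step $n=N-1$ cost a bounded factor. Allowing constants to depend on $\eps$ from here on, we get $|u_n|+\beta_n+\|Z_n\|\le C(\sigma_n/\sigma_k)^\delta$. This bounds the last two terms of \eqref{decbound}. Subtract from each $Z_j$ the constant provided by Lemma~\ref{lem:flow}. Since $\delta<\eta$,
\[
\|Y_n\|_{n,1/2}\le C\sum_{j=k}^n(\sigma_j/\sigma_k)^\delta(\sigma_n/\sigma_j)^\eta\le C(\sigma_n/\sigma_k)^\delta .
\]

\emph{Proof of \eqref{dim}.} If $1/\sigma_k\le t\le1/\sigma_N$, choose $n$ with $\rho\le\sigma_nt\le1$. Then use $[H_N,Y_n]J=H_NY_nJ$, \eqref{decbound} and Lemma~\ref{lem:weights}. For $t>1/\sigma_N$ use the gap $\sigma_N/2$ of $H_N$. For $t<1/\sigma_k$, \eqref{heat} gives the stronger bound $C\sigma_k(\sigma_kt)^{-3/4}$.
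\end{proof}

\begin{lemma}\label{lem:composite}
Let $n_0\le k\le N$, and let $X$ be an invariant linear combination of products at scale $k$ with the same times and bounded total weight. Then
\[
\|e^{-tH_N}P^\perp X(H_N)J\|\le C(\sigma_kt)^{-1-\delta}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{taylor} with $H'=H_{n+1}$. Use \eqref{ope} for the invariant operator $X(H_n)$ and the vector operator $X^\bullet(H_n)$. Note that $\|TY\|_{n,3/4}\le\|Y\|_{n,1/4}$ for $Y$ on $\HH_n$. With $\Phi_n=gS\cdot\phi(1_{(\sigma_{n+1},\sigma_n]}v_N)$ we have $\sigma_n(T-E)=H_{n+1}-H_n-\Phi_n$. Therefore
\[
\sigma_k\big(X(H_{n+1})-X(H_n)\big)=-\sigma_k\tau c\,(H_{n+1}-H_n)+u\Phi_n+\sigma_{n+1}B^{(n+1)} .
\]
Here $u=\sigma_k\tau c-z$ is bounded and independent of $n$. The operator $B^{(n+1)}$ on $\HH_{n+1}$ is invariant, and $\|B^{(n+1)}\|_{n+1,3/4}\le C(\sigma_n/\sigma_k)^{\eta/2}$ because $\eta-\delta\ge\eta/2$. Summing over $n$ gives
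\[
\sigma_kX(H_N)=-\sigma_k\tau c\,H_N+u\,gS\cdot\phi(1_{(0,\sigma_k]}v_N)+\sum_{n=k}^N\sigma_nB^{(n)},
\]
where $B^{(k)}=X(H_k)+\sigma_k\tau c\,h_k$ satisfies $\|B^{(k)}\|_{k,3/4}\le C$. The first term annihilates $J$. Apply \eqref{dim} to each of the others. The sum converges because $\eta/2>\delta$.
\end{proof}

\subsection{Ward identities and the scaling limit}

For $y_1<\dots<y_r$ write
\[
\la O_1(y_1)\cdots O_r(y_r)\ra=\tr J^*O_1e^{-(y_2-y_1)H_N}O_2\cdots O_rJ,
\]
and for other distinct times put the factors in chronological order. Let $X_L=\prod_iS_{a_i}(Lt_i)$ and $G_N(L\mathbf t)=\la X_L\ra$. By (i), $G_N\to G_{\mathbf a}$ as $N\to\infty$. We use the notation $\la\Theta(y);X_L\ra=\la\Theta(y)X_L\ra-\la\Theta\ra\la X_L\ra$.

\begin{lemma}\label{lem:contact}
Let $\Theta=gS\cdot\phi(\chi_N\omega^{(1-\eps)/2}\tilde\kappa)$, where $\tilde\kappa$ is real and bounded, vanishes on $(1,\infty)$, and equals a constant $u$ on $(0,\omega_0]$. Let $\xi(y)=1$ or $\xi(y)=y$. For large $L$ and $\sigma_NL<1$,
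\[
\int_\R\xi(y/L)\la\Theta(y);X_L\ra\,dy=u\sum_{i=1}^r\xi(t_i)\,\la X_L\ra+O(L^{-r\delta-\delta}).
\]
For given $\eps$, $\omega_0$ and a bound on $\tilde\kappa$, the error is uniform in $N$ and $\kappa$, and locally uniform in $g$ and in distinct times $\mathbf t$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:irr} applies to $\Theta$ with $k=n_0$. Choose $n$ with $1\le\sigma_nL<1/\rho$. Then $m_n\le CL^{-\delta}$ by \eqref{gflow}. Fix $y_0>1+\max|t_i|$.

Suppose $|y|\ge y_0L$. Since $P\Theta J=\la\Theta\ra J$, taking the connected part amounts to inserting $P^\perp$ between $\Theta$ and the other operators. As $\Theta$ is invariant, we may average those operators over $K$. After adding a factor $e^{-LH_N/2}$ at each end, they form $m_n^r$ times an invariant combination of products at scale $n$. The remaining time to $y$ is comparable to $|y|$. Splitting it in two, we get from \eqref{dim} and Lemma~\ref{lem:composite}
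\begin{equation}\label{far}
|\la\Theta(y);X_L\ra|\le Cm_n^r\,|y|^{-1-\delta}\,|y/L|^{-1-\delta}.
\end{equation}
So this region contributes $O(m_n^rL^{-\delta})$.

For $|y|<y_0L$ use \eqref{decomp}, and put $\Xi(y)=\la Y_n(y);X_L\ra$. By \eqref{decbound}, \eqref{ind} and \eqref{heat},
\begin{equation}\label{near}
|\Xi(y)|+|\la\Theta_n(y);X_L\ra|\le Cm_n^rL^{-\delta}\sum_i|y/L-t_i|^{-7/8}.
\end{equation}
Hence $\sigma_n\Theta_n$ contributes $O(m_n^rL^{-\delta})$. Away from the points $Lt_i$ we have $\la[H_N,Y_n](y);X_L\ra=-\Xi'(y)$. Integrate by parts. By \eqref{near}, the terms at $\pm y_0L$ and the term containing $L^{-1}\xi'$ are $O(m_n^rL^{-\delta})$. There remains $\sum_i\xi(t_i)\big(\Xi(Lt_i+)-\Xi(Lt_i-)\big)$. The $i$-th jump is $\la X_L\ra$ with $S_{a_i}$ replaced by $[S_{a_i},Y_n]$. By \eqref{decbound} it equals $u\la X_L\ra+O(m_n^rL^{-\delta})$.
\end{proof}

\begin{lemma}\label{lem:ward}
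Fix $N$. Let $X=\prod_iS_{a_i}(y_i)$ with distinct times, and let $\Theta=gS\cdot\phi(\tilde v)$, where $\tilde v$ is real, bounded, and supported in $[\sigma_N,1]$. Under the variation $v_N\mapsto v_N+\theta\tilde v$,
\begin{equation}\label{ward1}
\partial_\theta G_N(\mathbf y)\big|_{\theta=0}=-\int_\R\la\Theta(y);X\ra\,dy .
\end{equation}
If $\kappa$ is smooth and $\tilde v=\frac12v_N-\omega v_N'$, then
\begin{equation}\label{ward2}
\sum_iy_i^2\,\partial_{y_i}G_N(\mathbf y)=-2\int_\R y\,\la\Theta(y);X\ra\,dy .
\end{equation}
\end{lemma}

\begin{proof}
First work on a finite time interval $[y_-,y_+]$, with the Fock vacuum at both ends and a trace over $V$, and without subtracting the ground state energy. The Dyson series and Wick's theorem express the resulting amplitude as
\[
\mathcal Z[X]=\sum_{l=0}^\infty\frac1{2^ll!}\sum_{b_1,\dots,b_l}\int_{[y_-,y_+]^{2l}}\tr\mathcal T\Big[X\prod_{j=1}^lS_{b_j}(x_j)S_{b_j}(x_j')\Big]\prod_{j=1}^l\mathcal C(x_j,x_j')\,dx_j\,dx_j' .
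\]
Here $\mathcal T$ orders the matrices by their time labels, and $\mathcal C(x,x')=g^2\int v_N^2e^{-\omega|x-x'|}d\omega$. The series and its first variations converge absolutely. Inserting $-\int\xi(y)\Theta(y)\,dy$ is the same as varying $\mathcal C$ by
\begin{equation}\label{varC}
\big(\xi(x)+\xi(x')\big)\,g^2\int v_N\tilde v\,e^{-\omega|x-x'|}\,d\omega .
\end{equation}
The case $\xi=1$ is the variation of $v_N$ in the statement.

The trace depends only on the order of the times. Hence moving $y_i$ and $y_\pm$ by $\mu_\theta(x)=x/(1-\theta x)$ has the same effect as replacing $\mathcal C$ by $\mu_\theta'(x)\mu_\theta'(x')\mathcal C(\mu_\theta(x),\mu_\theta(x'))$. The derivative of this kernel at $\theta=0$ is
\[
(x+x')\,g^2\int v_N^2\,(2+\omega\partial_\omega)e^{-\omega|x-x'|}\,d\omega .
\]
After an integration by parts this is \eqref{varC} with $\xi(x)=2x$ and $\tilde v=\frac12v_N-\omega v_N'$. Thus both identities hold for $\mathcal Z[X]/\mathcal Z[1]$, with additional terms $y_\pm^2\partial_{y_\pm}$ on the left of \eqref{ward2}.

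Now let $y_\pm\to\pm\infty$. The overlap $J^*(1\otimes\Omega)$ is a scalar. Suppose it is non-zero. Since $H_N$ has a gap, the ratio converges exponentially to $G_N$, together with its derivatives, and the additional terms vanish. Since $\Theta$ is invariant, the connected functions decay exponentially in $y$, uniformly in $y_\pm$. This proves the identities. The squared modulus of the overlap is real analytic in $g\in[0,g_0]$, because the ground state eigenvalue stays isolated with constant multiplicity, and it equals $1$ at $g=0$. So it has finitely many zeros. At these the identities follow by continuity in $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} (iii), (iv) and (v)]
Put $\Psi_L(g,\kappa)=g^rL^{r\delta}G_{\mathbf a}(L\mathbf t)$.

\emph{Universality and convergence.} Join two admissible pairs with a common $\omega_0$ by interpolating $g$ and $g\kappa$ linearly in a parameter $\theta$. The derivative of the interaction is an operator $\Theta$ as in Lemma~\ref{lem:contact}, with $u=\partial_\theta\log g$. By that lemma and \eqref{ward1},
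\[
\partial_\theta\big(g^rG_N(L\mathbf t)\big)=O(L^{-r\delta-\delta}).
\]
Any two admissible pairs are joined by three such segments: decrease $g$, change $\kappa$, and increase $g$. Integrating and letting $N\to\infty$ gives
\begin{equation}\label{univ}
\Psi_L(g_1,\kappa_1)-\Psi_L(g_2,\kappa_2)=O(L^{-\delta}).
\end{equation}
We may therefore assume $g\le g_0(\omega_0/2)$. For $1/2\le\lambda\le1$, a dilation of the frequencies shows that the Hamiltonian with parameters $(g\lambda^\delta,\kappa(\cdot/\lambda))$ is unitarily equivalent to $\lambda H$. Hence
\[
\Psi_{\lambda L}(g,\kappa)=\Psi_L(g\lambda^\delta,\kappa(\cdot/\lambda))=\Psi_L(g,\kappa)+O(L^{-\delta}),
\]
uniformly in $\lambda$. Summing over dyadic scales shows that $\Psi_L$ converges at the rate $L^{-\delta}$. With \eqref{univ} this proves (iii), where $G^*_{\mathbf a}=\delta^{-r/2}\lim\Psi_L$.

\emph{Maps near the identity.} Covariance of $G^*$ under translations is clear, and covariance under dilations follows from the existence of the limit. By \eqref{univ} we may take $\kappa$ smooth. Then
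\[
\tfrac12v_N-\omega v_N'=\chi_N\,\omega^{(1-\eps)/2}(\delta\kappa-\omega\kappa')-\omega\chi_N'v .
\]
Lemma~\ref{lem:contact} applies to the first term, with $u=\delta$. The second gives an invariant operator $\Theta'$ with $\|\Theta'\|_{N,3/4}\le C\sigma_N$. We show that, for fixed $L$, its contribution to \eqref{ward2} vanishes as $N\to\infty$. For $|y|\le y_0L$ this follows from $\|\Theta'(1+H_N)^{-1/2}\|\to0$. For $|y|\ge y_0L$ we argue as for \eqref{far}, using Lemma~\ref{lem:composite} and the gap of $H_N$. With some $c_*>0$ this bounds the contribution by
\[
C_L\int_0^\infty y\cdot\sigma_N(\sigma_Ny)^{-3/4}e^{-c_*\sigma_Ny}\cdot y^{-1-\delta}\,dy\le C_L'\,\sigma_N^\delta .
\]
We conclude that
\[
\sum_i\big(t_i^2\partial_{t_i}+2\delta t_i\big)\big[G_N(L\mathbf t)\big]=O(L^{-r\delta-\delta})+o(1)\qquad(N\to\infty),
\]
locally uniformly in distinct times. Integrate this along the flow $\mu_\theta$, multiply by $L^{r\delta}$, and let first $N$ and then $L$ tend to infinity. This proves (iv) for $\mu_\theta$ with small $\theta$, and hence for all maps near the identity.

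\emph{The point at infinity.} We next show that for fixed $\mathbf t$, $\mathbf a$ and $b$,
\begin{equation}\label{cyclic}
G^*_{b,\mathbf a}(y,\mathbf t)-G^*_{b,\mathbf a}(-y,\mathbf t)=o(y^{-2\delta})\qquad(y\to\infty).
\end{equation}
Choose $k$ and $n$ with $\sigma_kL$ and $\sigma_nLy$ in $[1,1/\rho)$. Add a factor $e^{-LH_N}$ at each end of the operator product in $X_L$, and write the result as $m_k^rX$, with $X$ a product at scale $k$. Averaging over $K$ replaces the pair $S_b,X$ by the sum over $c$ of the pairs $S_c,X_c$, where $X_c=\int_K\mathcal R_{cb}\,UXU^*$ is a vector operator. Here $U$ denotes the action on $\HH_N$. By \eqref{ope} and \eqref{heat},
\[
\la S_b(\pm Ly)X_L\ra=z\,m_k^{r-1}\sum_c\big\la S_c(0)S_c(L(y+\alpha_\pm))\big\ra+O(m_k^rm_ny^{-\eta}).
\]
The shifts $\alpha_\pm$ depend only on $\mathbf t$. The number $z$ is bounded uniformly in $N$ and $L$, and is the same for both signs. The limiting two-point function is a multiple of $y^{-2\delta}$. Subtracting and passing to the limit therefore bounds the left side of \eqref{cyclic} by $C(y^{-1-2\delta}+y^{-\delta-\eta})$. Since $\eta>\delta$, this proves \eqref{cyclic}.

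View $\R\cup\{\infty\}$ as a circle, and put $\hat G=G^*\prod_i(1+t_i^2)^\delta$. For a rotation, (iv) says that $\hat G$ is invariant. We know this as long as no point crosses $\infty$. In particular, applying a small fixed rotation shows that $\hat G$ has continuous one-sided limits when one point tends to $\pm\infty$. By \eqref{cyclic} these limits agree. So $\hat G$ is invariant under all rotations. Rotations and affine maps generate $PSL(2,\R)$, which proves (iv).

\emph{Non-Gaussianity.} The expansion in (v) follows from \eqref{lead} and \eqref{gflow}. It shows that the two-point function is non-zero for small $\eps_0$. With \eqref{casimir} it also gives
\[
\sum_{a,b}\big(G^*_{aabb}-G^*_{abab}\big)(1,2,3,4)=S^2+O(\eps^{1/4}).
\]
Wick's rule would make the left side $O(\eps^{1/4})$, because to leading order the two-point function is the symmetric, time independent matrix $\tr(S_aS_b)$.
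\end{proof}

\section{Applications}\label{sec:app}

A massless scalar field on $\R^3$ with coupling function $|k|^{-(1+\eps)/2}\kappa(|k|)$ interacts only through its rotation invariant modes. On these it reduces to \eqref{ham}, with a factor $\sqrt{4\pi}$ absorbed in $g$. Thus $\eps=0$ is the critical infrared behavior considered in \cite{HH,HHsb}, while $\eps>0$ has the spectral density of a free field in $4-\eps$ space-time dimensions.

We consider the operators
\begin{align*}
H_{\rm I}&=H_f+g\sum_{a=1}^3S_a\phi_a(v),\\
H_{\rm II}&=H_f+\frac g{\sqrt2}\big(\sigma_x\phi_1(v)+\sigma_y\phi_2(v)\big),\\
H_{\rm III}&=H_f+g\sum_{a=1}^{n^2-1}T_a\phi_a(v).
\end{align*}
In $H_{\rm I}$, the Bose--Kondo model, the $S_a$ are the spin matrices for any spin $j\ge1/2$. The operator $H_{\rm II}$ is the two-bath spin-boson model of \cite{GWDV}, with Pauli matrices $\sigma_x,\sigma_y$. In $H_{\rm III}$ the $T_a$ form an orthogonal basis of the traceless Hermitian $n\times n$ matrices, $n\ge2$, with common length fixed by \eqref{casimir}.

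\begin{theorem}\label{thm:models}
All conclusions of Theorem~\ref{thm:main} hold for $H_{\rm I}$, $H_{\rm II}$ and $H_{\rm III}$. For $H_{\rm I}$ and $0<g\le g_0$ we have, as $t\to\infty$,
\[
G_{ab}(0,t)=\delta_{ab}\times
\begin{cases}
\dfrac{j(j+1)}{6g^2\log t}\,\big(1+o(1)\big),&\eps=0,\\[3mm]
\dfrac{\eps\,c_2}{2g^2}\;t^{-\eps}\big(1+O(t^{-\eps/2})\big),&0<\eps\le\eps_0 .
\end{cases}
\]
In the second case, for $t_1<t_2<t_3$ and with $\epsilon_{abc}$ the antisymmetric tensor,
\[
G^*_{abc}(t_1,t_2,t_3)=\frac{i\,c_3\,\epsilon_{abc}}{\big((t_2-t_1)(t_3-t_2)(t_3-t_1)\big)^{\eps/2}} .
\]
The constants depend only on $j$ and $\eps$, and satisfy $c_2=\frac13j(j+1)+O(\eps^{1/4})$ and $c_3=\frac16j(j+1)+O(\eps^{1/4})$.
\end{theorem}

\begin{proof}
In each case the coupling matrices act irreducibly, so (a) holds. For (b) it suffices that the complexification of $\mathcal R$ be irreducible and occur exactly once in the matrices on $V$.

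For $H_{\rm I}$ take $K=SU(2)$. The matrices on $V$ decompose into the spins $0,1,\dots,2j$, each occurring once. For $H_{\rm II}$ take the subgroup of $SU(2)$ generated by the matrices $e^{i\theta\sigma_z}$ and $i\sigma_x$. It acts irreducibly on $\C^2$. The spans of $1$, of $\sigma_z$, and of $\sigma_x,\sigma_y$ are inequivalent irreducible representations. For $H_{\rm III}$ take $K=SU(n)$. The matrices split into the trivial and the adjoint representation.

For $H_{\rm I}$, invariance makes the two- and three-point functions proportional to $\delta_{ab}$ and $\epsilon_{abc}$. The group $PSL(2,\R)$ acts transitively on increasing triples, so (iv) determines the dependence on the times. The constants follow from (ii), (v), and the identities $\tr(S_aS_b)=\frac13j(j+1)\delta_{ab}$ and $\tr(S_aS_bS_c)=\frac i6j(j+1)\epsilon_{abc}$.
\end{proof}

In the notation of \cite{WV} we have $s=1-\eps$ and $\alpha=g^2/2$. Thus \eqref{gflow} agrees with the perturbative value $\alpha^*\approx(1-s)/4$ of the fixed point coupling.

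\appendix
\section{Appendix}

Here we show that the restriction to small $g$ in Theorem~\ref{thm:main} is necessary when $\eps>0$. The argument combines an infrared bound with a double commutator estimate, in the manner of Dyson, Lieb, and Simon \cite{DLS}.

\begin{theorem}
Assume the hypotheses of Section~\ref{sec:abst}, and fix $\kappa$ and $0<\eps<1$. For all sufficiently large $g$ there are an index $a$ and a minimizing sequence such that $\lim_j\la\psi_j,S_a\psi_j\ra\ne0$. Consequently the ground state is not unique.
\end{theorem}

\begin{proof}
By \eqref{casimir} the matrix $S_a$ is traceless, so its average over $K$ vanishes. The last assertion therefore follows from the first by applying elements of $K$ to the sequence.

Put $\hat H=H-\inf\sigma(H)$, and suppose the first assertion fails. Then
\begin{equation}\label{nobreak}
\|1_{[0,\sigma]}(\hat H)\,S_a\,1_{[0,\sigma]}(\hat H)\|\to0\qquad(\sigma\to0)
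\end{equation}
for every $a$. Take unit vectors $\psi_j\in\Ran1_{[0,1/j]}(\hat H)$, and take all limits along a fixed free ultrafilter. For $\nu>0$ define the positive semidefinite form
\[
(A,B)_\nu=\lim_j2\re\big\la A\psi_j,\hat H(\hat H^2+\nu^2)^{-1}B\psi_j\big\ra .
\]
For the matrices and field operators used below, $\hat HA\psi_j=[H,A]\psi_j+o(1)$.

Put $v_\sigma=1_{(\sigma,\infty)}v$, $\ \Pi_a(w)=a_a^*(w)-a_a(w)$, and $I(\nu)=\int2\omega v_\sigma^2(\omega^2+\nu^2)^{-1}d\omega$. With $w=v_\sigma/(\omega^2+\nu^2)$ we have
\[
[H,\phi_a(w)]=\Pi_a(\omega w),\qquad[H,\Pi_a(\omega w)]+\nu^2\phi_a(w)=\phi_a(v_\sigma)+gI(\nu)S_a .
\]
Hence $(A,\phi_a(v_\sigma)+gI(\nu)S_a)_\nu=\lim_j\la\psi_j,[A,\Pi_a(\omega w)]\psi_j\ra$. This equals $0$ for $A=S_a$ and $I(\nu)$ for $A=\phi_a(v_\sigma)$. Now let $\Pi=\Pi_a(v_\sigma/\omega)$ and $F=[H,\Pi]=\phi_a(v_\sigma)+gI(0)S_a$. The two identities just obtained give
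\[
I(\nu)+g^2\big(I(0)-I(\nu)\big)^2(S_a,S_a)_\nu=(F,F)_\nu\le2\lim_j\la\Pi\psi_j,\hat H\Pi\psi_j\ra=[F,\Pi]=I(0).
\]
Letting $\sigma\to0$, so that $I$ is now defined with $v$, we obtain
\begin{equation}\label{irb}
(S_a,S_a)_\nu\le\frac1{g^2(I(0)-I(\nu))},\qquad(S_a,\phi_a(v))_\nu=-gI(\nu)(S_a,S_a)_\nu .
\end{equation}

The spectral measures of $\hat H$ in the vectors $S_a\psi_j$ have bounded first moments. By \eqref{nobreak} their limit has no atom at $0$. Since $\int_0^\infty2E(E^2+\nu^2)^{-1}d\nu=\pi$ for $E>0$, the Schwarz inequality and Fubini's theorem give
\begin{equation}\label{sumrule}
\lim_j\re\la S_a\psi_j,B\psi_j\ra=\frac1\pi\int_0^\infty(S_a,B)_\nu\,d\nu\qquad\text{for }B=S_a\text{ and }B=\phi_a(v).
\end{equation}
By \eqref{casimir}, $\frac12\sum_a[S_a,[H,S_a]]=-gS\cdot\phi(v)$. So \eqref{irb} and \eqref{sumrule} yield
\[
\lim_j\sum_a\la S_a\psi_j,\hat HS_a\psi_j\ra\le\frac d\pi\int_0^\infty\frac{I(\nu)}{I(0)-I(\nu)}\,d\nu=:C_1 .
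\]
The constant $C_1$ does not depend on $g$. It is finite because $I(\nu)\le C(1+\nu^2)^{-1}$, $\ I(0)-I(\nu)\ge c\min(\nu^{1-\eps},1)$, and $\eps>0$. It follows that $(S_a,S_a)_\nu\le2C_1\nu^{-2}$. Using \eqref{sumrule} once more,
\[
S^2\le\frac d\pi\int_0^\infty\min\Big(\frac1{g^2(I(0)-I(\nu))},\frac{2C_1}{\nu^2}\Big)\,d\nu .
\]
By dominated convergence the right side tends to $0$ as $g\to\infty$. This is a contradiction for large $g$.
\end{proof}

\end{document}
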